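\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\eps}{\varepsilon}

\title{Balanced allocation: A sharp memory threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each of $m$ balls is offered two random bins out of $n$ and must be placed in
one of them. Taking the emptier bin keeps the maximum load within
$\log_2\log n+O(1)$ of the average, however large $m$ is. Ignoring the second
choice leaves a gap of order $\sqrt{(m/n)\log n}$ when $m\ge n\log n$. How much
memory does it take to benefit from the second choice?

We prove that there is a constant $c^*$, with $1.54<c^*<1.89$, such that the
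following holds for every fixed $\eps>0$ and $n\log n\le m\le 2^{\sqrt n}$. With
$(c^*+\eps)n$ bits of memory one can achieve the gap $\log_2\log n+O(1)$. With
$(c^*-\eps)n$ bits every algorithm has gap $\Omega(\sqrt{(m/n)\log n})$, the
same order as with one choice and no memory. The constant $c^*$ is the least
entropy per bin that the load vector of a two-choice process can sustain.
\end{abstract}

\section{Introduction}
Let $m$ balls arrive one at a time and be placed in $n$ bins. The \emph{gap},
$\Gap(m)$, is the maximum load minus the average load $m/n$. If every ball goes
to a uniformly random bin and $m\ge n\log n$, the gap is
$\Theta(\sqrt{(m/n)\log n})$ with high probability~\cite{RS}. (Logarithms are to
base $2$ unless we write $\ln$.) Now offer each ball two independent uniformly
random bins and take the emptier one. Azar, Broder, Karlin and
Upfal~\cite{ABKU} proved that for $m=n$ the gap drops to $\log\log n+O(1)$.
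Berenbrink, Czumaj, Steger and V\"ocking~\cite{BCSV} proved the same bound for
every $m$; see also~\cite{PTW,TW}. The second choice is thus most valuable in the
\emph{heavily loaded} case $m\gg n$, where it stops the imbalance from growing
with time.

Think, for example, of a dispatcher that distributes a long stream of records
among $n$ servers. Each record can be stored on either of two servers, and the
dispatcher knows about the loads only what it has kept in its own memory. How
large must this memory be?

Benjamini and Makarychev~\cite{BM} studied this question for $m=n$. They
observed that $o(n)$ bits are enough for maximum load $O(\log\log n)$: one can
count balls in clusters of bins instead of single bins. They also proved that
$n^{1-\delta}$ bits force maximum load $\Omega(\delta\log n/\log\log n)$. Alon,
Gurel-Gurevich and Lubetzky~\cite{AGL} independently obtained such a bound, with
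a better constant and for more choices. For $d=\Omega(\log n)$ choices they
showed that constant maximum load requires $\Omega(n/d)$ bits, and that this
order is right when $n/d=\Omega(\log^2n)$. (The ``load balancing with memory''
of~\cite{MPS,LSS} is a different problem, in which loads can be inspected and
remembered bins serve as extra choices.)

The lower bounds of~\cite{BM,AGL} are proved in a communication model, where the
memory is rewritten before every step by someone who sees all the loads. That
model hides the cost of balancing for a long time. Indeed, suppose that we are
told only the name of a lightest bin. Take this bin whenever it is offered, and
take the first choice otherwise. If its load is $z$ below the average, the sum
of squared deviations from the average grows by at most $1-2z/n$ in expectation.
Since the gap is at most $nz$, the time average of the expected gap is at most
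$n^2/2$, for any number of balls.

In this paper we consider the computational model, in which the algorithm has to
maintain its memory itself. An \emph{algorithm with $M$ bits} has at most $2^M$
states. At each step it sees its state, the two offered bins and fresh random
bits, and it selects one of the bins and a new state. There is no restriction on
running time. We show that in the heavily loaded case this model has a phase
transition at a critical number of bits per bin.

The critical number is defined by a problem that does not mention memory or
balance. A \emph{strategy} is an algorithm with unlimited memory. Let
$X_t\in\Z^n$ be its load vector after $t$ balls, and let $H$ denote Shannon
entropy. Put
\begin{equation}\label{eq:def}
h_n(T)=\inf_{\text{strategies}}\frac1{nT}\sum_{t=1}^T H(X_t),\qquad
h(b)=\liminf_{n\to\infty}h_n(bn),\qquad c^*=\sup_{b\in\mathbb N}h(b).
\end{equation}

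We first prove that with fewer than $c^*$ bits per bin the second choice is
worth at most a constant factor once $m\ge n\log n$.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ there is $\gamma>0$ with the following property. Let
$n\to\infty$ and $m/n\to\infty$. Then every algorithm with at most $(c^*-\eps)n$
bits satisfies
\[
\Gap(m)\ge\gamma\min\Bigl\{\frac mn,\ \sqrt{\frac mn\log n}\Bigr\}
\]
with probability $1-o(1)$. This holds even if the algorithm knows $m$ and is
told the number of the current step.
\end{theorem}

Next we prove that slightly more memory recovers the gap of~\cite{ABKU,BCSV} up
to an additive constant.

\begin{theorem}\label{thm:upper}
For every $\eps>0$ there is $C$ such that, for all large $n$, some algorithm
with at most $(c^*+\eps)n$ bits satisfies
\[
\Pr\bigl(\Gap(m)\le\log\log n+C\bigr)\ge1-1/n
\qquad\text{for every }m\le2^{\sqrt n}.
\]
The algorithm is told neither $m$ nor the number of the current step.
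\end{theorem}

Finally, we estimate the threshold.

\begin{theorem}\label{thm:const}
We have $1.54<c^*\le\log(e^2/2)<1.89$.
\end{theorem}

So the memory needed for gap $O(\log\log n)$ is asymptotically $c^*n$ bits
throughout the range $n\log\log n\ll m\le2^{\sqrt n}$. For $m=n^2$, say, the
best possible gap is $\Theta(\sqrt{n\log n})$ with $1.5n$ bits and at most
$\log\log n+O(1)$ with $1.9n$ bits. We do not know a closed form for $c^*$, and
we make no claim about the running time of the algorithm in
Theorem~\ref{thm:upper}.

The lower bound uses the standard fact that segments of a random input become
independent once the memory states between them are fixed. For related lower
bounds on counting in streams, see~\cite{BGW,Wang}. In our problem the algorithm
also influences the quantities being counted, and it never has to report them.
The upper bound uses Shannon's random coding argument for lossy compression
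(see~\cite{CT}) and a form of the layered induction of~\cite{ABKU}. An extremal
problem similar to \eqref{eq:def}, on small set systems with many maximal
chains, is treated by entropy methods in~\cite{ADKY}.

Theorems~\ref{thm:lower}, \ref{thm:upper} and~\ref{thm:const} are proved in
Sections~\ref{sec:lower}, \ref{sec:upper} and~\ref{sec:const}, respectively. The
first two proofs use that $c^*$ is finite. This follows from
Section~\ref{sec:const}, which relies only on Claims~\ref{cl:feasible}
and~\ref{cl:super}.

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
We show that the algorithm forgets $\Omega(n)$ bits about the loads in every
$O(n)$ steps, and that the forgotten parts add up like independent random
variables.

Let $M\le(c^*-\eps)n$. Fix $b$ with $h(b)>c^*-\eps/2$, so that
$h_n(bn)\ge c^*-\eps/2$ for large $n$. Split the process into
$J=\lfloor m/(bn)\rfloor$ phases of $bn$ balls and a remainder. Note that
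$J\to\infty$. Let $\sigma_j$ be the state at the start of phase $j$. Given
$\sigma_j=\sigma$, the algorithm acts in this phase as a strategy. Hence there is
a number $u(j,\sigma)\le bn$ such that the load vector formed by the first
$u(j,\sigma)$ balls of the phase has entropy at least $M+\eps n/2$, given
$\sigma_j=\sigma$. Let $\Delta_j$ be the load vector of the first
$u(j,\sigma_j)$ balls of the phase, and let $\sigma_j'$ be the state after these
balls. As $\sigma'_j$ takes at most $2^M$ values,
\begin{equation}\label{eq:forget}
H(\Delta_j\mid\sigma_j=\sigma,\ \sigma_j')\ge\eps n/2 .
\end{equation}
Let $\nu_{ji}$ be the conditional distribution of $\Delta_j(i)$ given
$\sigma_j$, $\sigma_j'$ and $\Delta_j(1),\dots,\Delta_j(i-1)$. Call a
distribution \emph{$\delta$-spread} if it has no atom of mass greater than
$1-\delta$. Call bin $i$ \emph{loose} if $\nu_{ji}$ is $\delta$-spread for at
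least $\delta J$ phases $j$.

\begin{lemma}\label{lem:loose}
There is $\delta\in(0,1/4]$, depending only on $\eps$, such that at least
$\delta n$ bins are loose with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Condition on $\sigma_j=\sigma$ and choose $i$ uniformly at random. Then
$\E\Delta_j(i)\le b$. By \eqref{eq:forget} and the chain rule, $\Delta_j(i)$ has
conditional entropy at least $\eps/2$ given $i$, $\sigma_j'$ and the earlier
coordinates. Let $q$ be the probability that $\Delta_j(i)$ differs from the most
likely value of $\nu_{ji}$, with ties broken in a fixed way. A nonnegative
integer variable with mean at most $a$ has entropy at most $\log(e(1+a))$.
Writing $H_2$ for the binary entropy function, we get
\[
\eps/2\le H_2(q)+q\log\bigl(e(1+b/q)\bigr).
\]
The right side tends to $0$ with $q$. So $q\ge4\delta$ for some $\delta>0$ that
depends only on $\eps$ and~$b$.

Let $Q_j$ be the fraction of bins $i$ for which $\nu_{ji}$ is $\delta$-spread.
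It is determined by the end of phase $j$, and its expectation given everything
before phase $j$ is at least $q-\delta\ge3\delta$. By Azuma's inequality,
$\sum_jQ_j\ge2\delta J$ with probability $1-o(1)$. This inequality fails if fewer
than $\delta n$ bins are loose.
\end{proof}

We now expose the final loads bin by bin. Let $\mathcal G_0$ be generated by all
the states $\sigma_j,\sigma_j'$ and by the positions of all balls that are not
counted in any $\Delta_j$. Let $\mathcal G_i$ be generated by $\mathcal G_{i-1}$
and $\Delta_1(i),\dots,\Delta_J(i)$. Then $X_m(i)$ is $\mathcal G_i$-measurable,
and the event that bin $i$ is loose belongs to $\mathcal G_{i-1}$.

\begin{claim}\label{cl:indep}
Given $\mathcal G_{i-1}$, the load $X_m(i)$ is a constant plus a sum of
independent variables with distributions $\nu_{1i},\dots,\nu_{Ji}$.
\end{claim}
\begin{proof}
By the Markov property, the joint probability of the data in $\mathcal G_0$ and
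of $\Delta_1,\dots,\Delta_J$ is a product of transition probabilities. The
vector $\Delta_j$ appears only in the factor
$\Pr(\Delta_j,\sigma_j'\mid\sigma_j)$. So, given $\mathcal G_0$, the vectors
$\Delta_j$ are independent, and each has its conditional distribution given
$\sigma_j,\sigma_j'$. Conditioning each of them on its own first $i-1$
coordinates preserves independence.
\end{proof}

Set $\ell=\min\{\lceil\delta^2J\rceil,\lfloor\frac18\log n\rfloor\}$ and
$G=\delta\sqrt{J\ell}/12$.

\begin{claim}\label{cl:two}
If $n$ and $J$ are large and bin $i$ is loose, then
\[
\Pr\bigl(X_m(i)<m/n-G\mid\mathcal G_{i-1}\bigr)\ge\frac14
\quad\text{or}\quad
\Pr\bigl(X_m(i)\ge m/n+G\mid\mathcal G_{i-1}\bigr)\ge\frac1{4\sqrt n}.
\]
\end{claim}
\begin{proof}
Condition on $\mathcal G_{i-1}$. For a $\delta$-spread distribution there is a
set such that both it and its complement have mass at least $\delta$. (Take the
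largest atom if its mass is at least $\delta$; otherwise add atoms until their
mass reaches $\delta$.) We can therefore sample the distribution as follows.
With probability $2\delta$, draw one value from the set and one from its
complement, and let a fair coin decide between them. Otherwise draw from the
remaining mass.

Do this for every $\delta$-spread $\nu_{ji}$, and reveal everything except the
fair coins. By Claim~\ref{cl:indep},
\[
X_m(i)=\mu+\sum_{r=1}^Ka_r\xi_r,
\]
where $\mu$, $K$ and $a_r\ge1/2$ have been revealed and the $\xi_r$ are
independent random signs. We have $K\ge\delta^2J$ with probability at least
$3/4$. Suppose that the first alternative fails. By symmetry of the signs,
$\Pr(\mu<m/n-G)<1/2$. So with probability at least $1/4$, both $\mu\ge m/n-G$
and $K\ge\delta^2J$.

In that case divide the $K$ terms into $\ell$ groups of at least $K/(2\ell)$
terms. The sum $S$ of a group is symmetric and satisfies
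$\E S^4\le3(\E S^2)^2$. By the Paley--Zygmund inequality,
$S\ge\frac12\sqrt{\E S^2}\ge\frac14\sqrt{K/(2\ell)}$ with probability at least
$3/32$. This happens in all groups with probability at least
$16^{-\ell}\ge n^{-1/2}$, and then
$\sum_ra_r\xi_r\ge\sqrt{K\ell}/6\ge2G$.
\end{proof}

By Lemma~\ref{lem:loose}, with probability $1-o(1)$ one of the two alternatives
holds for at least $\delta n/2$ bins. The probability that the second holds for
that many bins and yet no bin reaches $m/n+G$ is at most
$(1-1/(4\sqrt n))^{\delta n/2}=o(1)$. By Azuma's inequality, the probability
that the first holds for that many bins and yet fewer than $\delta n/16$ bins
end below $m/n-G$ is also $o(1)$. If $\delta n/16$ bins do end below $m/n-G$,
then some bin exceeds the average by $\delta G/16$. Hence
$\Gap(m)\ge\delta G/16$ with probability $1-o(1)$. Since $J$ has order $m/n$,
this proves Theorem~\ref{thm:lower}.\qed

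\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}
Definition \eqref{eq:def} gives us a strategy whose load vector is cheap to
store. But this strategy works only for a bounded number of balls per bin, it
needs an exactly known starting point, and it need not balance the loads at all.
We first show that its final load vector can be approximated using very few
bits. We then build a continuous-time process on a constant number of bins,
called a \emph{cell}. The cell repeatedly runs the strategy and moves the loads
to the approximation, and from time to time it cancels the accumulated
imbalance. It is free to use arrival rates that two choices could not produce.
Finally, we show that two choices do suffice to simulate many independent cells
together, provided that the cells are at different stages of their work.

We begin with two simple facts. A distribution $p$ on $n$ bins is
\emph{feasible} if $p(S)\ge(|S|/n)^2$ for every set of bins $S$. The necessity of
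this condition in the next claim is the starting point of~\cite{BM}.

\begin{claim}\label{cl:feasible}
Some randomized rule for choosing between the two offered bins places the ball
according to $p$ if and only if $p$ is feasible.
\end{claim}
\begin{proof}
A rule is a way to send mass $1/n^2$ from each ordered pair of bins to its
members so that bin $i$ receives $p_i$. The pairs that lie inside $S$ have total
mass $(|S|/n)^2$. Apply the max-flow min-cut theorem.
\end{proof}

\begin{claim}\label{cl:super}
Every strategy on $n$ bins satisfies
$\sum_{t=s+1}^{s+T}H(X_t\mid X_s)\ge nTh_n(T)$ for all $s,T$. Consequently,
$h_n(aT)\ge h_n(T)$ and $h(ab)\ge h(b)$ for positive integers $a$.
\end{claim}
\begin{proof}
Given $X_s=x$, the process $X_{s+t}-x$ is the load vector of a strategy, which
samples the first $s$ steps internally. For the second statement, sum over $a$
consecutive blocks and use that conditioning does not increase entropy.
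\end{proof}

\paragraph{Choosing the strategy.}
We choose a large integer $k$, then a cell size $w$, and then let $n\to\infty$.
In this section the constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$
are absolute. A subscript $w$ allows them to depend on everything except $n$ and
time, and $o(1)$ refers to $n\to\infty$. Let
\[
b=((k-1)!)^{10},\qquad B=(k!)^{10}=k^{10}b .
\]

\begin{lemma}\label{lem:template}
For infinitely many $k$ there are $w\ge k^3B$, a strategy on $w$ bins, integers
$T\in[Bw/2,Bw]$ and $s\in[T-bw,T]$, and a map $f$ such that:
\begin{enumerate}
\item[(a)] the distribution of the next ball depends only on the current load
vector;
\item[(b)] $\sum_{t\le T}H(X_t)\le(c^*+O(k^{-1/4}))wT$;
\item[(c)] $f(X_T)$ is a load vector with $s$ balls, and $f(X_T)\le X_T$ in every
coordinate;
\item[(d)] $H(f(X_T))=O(k^{-3/4}w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $h((k!)^{10})$ is nondecreasing and bounded, and $\sum1/k$
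diverges. So $h(B)-h(b)\le1/k$ for infinitely many $k$. Fix a large such $k$.
Choose $w\ge k^3B$ and a strategy on $w$ bins with
\[
h_w(bw)\ge h(b)-1/k,\qquad \sum_{t\le Bw}H(X_t)\le(h(B)+1/k)Bw^2 .
\]
Replace the distribution of ball $t+1$ by its conditional distribution given
$X_t$, which is feasible. This gives (a) and does not change the distribution of
any $X_t$.

Let $s(t)$ be the largest multiple of $bw$ that is smaller than $t$.
Claim~\ref{cl:super} bounds the sum of mutual informations:
\[
\sum_{t=1}^{Bw}I(X_t;X_{s(t)})
=\sum_{t=1}^{Bw}\bigl(H(X_t)-H(X_t\mid X_{s(t)})\bigr)\le3Bw^2/k .
\]
Hence some $T\in[(1-k^{-1/4})Bw,Bw]$ has $I(X_T;X_s)\le3k^{-3/4}w$, where
$s=s(T)$. This $T$ satisfies (b).

For a possible value $x$ of $X_T$, let $p(x)=\Pr(X_s\le x)>0$. The distribution
of $X_s$ given $X_T=x$ is supported on $\{y:y\le x\}$. Its relative entropy with
respect to the distribution of $X_s$ is therefore at least $\log(1/p(x))$, and
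so $\E\log(1/p(X_T))\le I(X_T;X_s)$. Draw independent copies $y_1,y_2,\dots$ of
$X_s$, and let $J(x)$ be the first index $j$ with $y_j\le x$. Since
$\E J(x)=1/p(x)$, we can fix the sequence so that
$\E\log J(X_T)\le I(X_T;X_s)$. Put $f(x)=y_{J(x)}$. Then (c) holds. Since
$\sum_j1/(2j^2)\le1$, we have $H(J(X_T))\le2\E\log J(X_T)+1$, which gives (d).
\end{proof}

\paragraph{One cell.}
Fix such data with $k$ large, and set
\[
R=\lceil k^{1/2}\rceil,\quad A=\lceil k^{1/3}\rceil B,\quad \tau=k^5b,\quad
D=\lfloor T/w\rfloor,\quad
\rho_j=\tfrac12\max\{2^{-2^j},n^{-1/3}\}\ \ (j\ge0).
\]
A cell has $w$ bins, which are empty at time $0$. Let $L_i(t)$ be the load of
bin $i$ at time $t\ge0$, and call $Z_i(t)=L_i(t)-\lfloor t\rfloor$ its
\emph{excess}. The cell keeps a \emph{target} $v\in\Z^w$ with $|v_i|<A$,
initially zero. To \emph{steer} bin $i$ means to give it balls at rate $1.1$
while $Z_i<v_i$ and at rate $0.9$ otherwise. There are three kinds of stages.
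\begin{itemize}
\item \emph{Run}, of length $D+\tau$. Pick a uniformly random cyclic shift $\pi$
of the $w$ bins. Start a fresh \emph{simulation} of the strategy of
Lemma~\ref{lem:template}, with virtual balls arriving as a Poisson process of
rate $w$. Whenever a virtual ball lands in $\pi(i)$, bin $i$ gets a ball. The
simulation stops after $T$ virtual balls. At that moment add
$f(X_T)(\pi(i))-\lfloor s/w\rfloor$ to each $v_i$, truncate the result to
$[-A+1,A-1]$, and steer all bins for the rest of the stage. If the stage ends
first, drop the simulation and leave $v$ unchanged.
\item \emph{Lock}, of length $k$. Let $t_1$ be the time at which the stage ends.
Bin $i$ gets balls at rate $1.1$ while $L_i<t_1+v_i$, and at rate $k^{-4}$
otherwise.
\item \emph{Return}, of length $200A$. Let $v^0$ be the target at the start of
the stage. After $j$ full time units the target is $(1-j/(200A))v^0$, rounded
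toward zero. All bins are steered.
\end{itemize}
A \emph{cycle} consists of $R$ runs and then one return, each of these stages
being followed by a lock. It has length $P=R(D+\tau+k)+200A+k$ and ends with
$v=0$. The cell repeats cycles forever. The return takes a fraction
\[
\phi=200A/P=\Theta(k^{-1/6})
\]
of the cycle.

One rule overrides all of the above. A bin with $Z_i\le-A$ gets balls at rate
$1.1$, and a bin with $Z_i=A+j$, $j\ge0$, gets balls at rate $\rho_j$. Such bins
ignore the virtual balls; the simulation itself is unaffected.

We call the shifts, simulations and targets the \emph{plan}. It does not depend
on the loads, and its evolutions in different cycles are independent and
identically distributed. All balls that are not copies of virtual balls are
generated by thinning Poisson processes, one for each bin, independent of the
plan. Let $\lambda_i$ be the current rate at which bin $i$ gets balls. By
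feasibility, a virtual ball lands in a given bin with probability at most
$1-(1-1/w)^2$. So we always have $\lambda_i\le2-1/w$.

\begin{claim}\label{cl:steer}
There is an absolute constant $c>0$ such that the following holds for $x\ge0$,
conditionally on the whole plan.
\begin{enumerate}
\item[(1)] Suppose that bin $i$ is steered during $[t_0,t)$, subject to the
overriding rule, and let $Y=Z_i-v_i$. Given the history up to time $t_0$,
\[
\Pr\Bigl(|Y(t)|>\bigl(|Y(t_0)|-(t-t_0)/20\bigr)_++x\Bigr)=O(e^{-cx}).
\]
\item[(2)] For every $t$, $\Pr(|Z_i(t)|>A+x)=O(e^{-cx})$.
\end{enumerate}
\end{claim}
\begin{proof}
(1) Over an interval of length $u$, the quantity $\lfloor t\rfloor+v_i$ grows by
at least $0.99u-O(1)$ and at most $1.01u+O(1)$. While $Y\ge0$ we have
$\lambda_i\le0.9$, also under the overriding rule. So the balls received at such
times are among the points of a Poisson process $\Pi$ of rate $0.9$. Suppose
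$Y(t)\ge0$, and let $t'\ge t_0$ be the earliest time such that $Y\ge0$ on
$[t',t]$. Either $t'=t_0$ or $Y(t')=O(1)$. Therefore
\[
Y(t)\le\bigl(Y(t_0)-(t-t_0)/20\bigr)_+
+\sup_{0\le u\le t-t_0}\bigl(\Pi(t-u,t]-0.94u\bigr)+O(1).
\]
The supremum has an exponential tail, by Chernoff bounds summed over integer
$u$. While $Y<0$ the rate is $1.1$, and the same argument with $1.06$ in place of
$0.94$ bounds $-Y(t)$.

(2) In all stages the rate is at most $0.9$ while $Z_i\ge A$, and equals $1.1$
while $Z_i\le-A$. Apply the two halves of the argument with $t_0=0$ to $Z_i-A$
and to $Z_i+A-1$.
\end{proof}

During a simulation that began at time $t_0$ and has current load vector $X$, we
say that bin $i$ is \emph{on track} if
$Z_i=v_i+X(\pi(i))-\lfloor t-t_0\rfloor$. During a return, it is on track if
$|Z_i-v_i|\le k$. In all other cases it is \emph{off track}.

\begin{lemma}\label{lem:track}
There is $\theta=\Theta(k^{-2})$ such that $\Pr(|Z_i(t)|\ge A)\le\theta$ for all
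$i$ and $t$. If $t$ lies in a return or in the first $D-1$ time units of a run,
then bin $i$ is off track at time $t$ with probability at most $\theta$.
\end{lemma}
\begin{proof}
First consider a lock that begins with $|Z_i-v_i|\le k/100$ and $|v_i|\le A/2$.
The bin needs between $0.99k$ and $1.01k$ balls to reach the load $t_1+v_i$. It
gets them in time with probability $1-e^{-\Omega(k)}$, and it then gets a
further ball with probability at most $k\cdot k^{-4}$. Until such a further ball,
$|Z_i-v_i|\le2k$ and the overriding rule does not apply. So with probability
$1-O(k^{-3})$ we have $|Z_i|<A$ throughout the lock and $Z_i=v_i$ at its end.

Next, every cycle begins with $Z_i=0$ with probability $1-O(k^{-3})$. This is
clear for the first cycle. For a later one, Claim~\ref{cl:steer}(2) gives
$|Z_i-v_i|\le3A$ at the start of the preceding return, and
Claim~\ref{cl:steer}(1) then gives $|Z_i|\le k/100$ at its end, both with
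probability $1-e^{-\Omega(k)}$. The lock does the rest.

Now consider the cycle that contains $t$. Let $x_r=X_T(\pi(i))$ and
$y_r=f(X_T)(\pi(i))$ in its $r$th run, where a dropped simulation is completed
for the purpose of this definition. The pairs $(x_r,y_r)$ are independent, and
$0\le y_r\le x_r$. Since $\pi$ is uniform, $\E y_r=s/w$ and $\E(x_r-y_r)\le b$.
Also $x_r$ is stochastically dominated by $\mathrm{Bin}(T,2/w)$, so
$\E e^{y_r/B}=O(1)$. For each $r$, each of the following statements fails with
probability $O(k^{-3})$:
\begin{itemize}
\item the $r$th simulation lasts between $D-1$ and $D+2$ time units
(Chebyshev's inequality; the variance is $T/w^2\le k^{-3}$);
\item $x_r\le3B$ (Chernoff's bound);
\item $x_r-y_r\le\tau/100$ (Markov's inequality);
\item $|\sum_{r'\le r}(y_{r'}-\lfloor s/w\rfloor)|\le A/2$ (Bernstein's
inequality gives $\exp(-\Omega(k^{1/6}))$).
\end{itemize}
Condition on a plan of this cycle for which they hold for all $r$. Then no
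truncation of $v_i$ occurs, and $|v_i|\le A/2$ throughout the cycle.

Suppose that a run begins at time $t_0$ with $Z_i=v_i$. During its simulation
$|Z_i-v_i|\le3B$, so $|Z_i|<A$ and the bin stays on track. With probability
$1-e^{-\Omega(k)}$ the bin gets at most $k$ balls between the end of the
simulation and time $t_0+D+2$. During that interval the new target then
satisfies
\[
|Z_i-v_i|\le x_r-y_r+b+2+k\le\tau/50 .
\]
By Claim~\ref{cl:steer}(1), we have $|Z_i-v_i|\le\tau$ at any given later time
of the run, and $|Z_i-v_i|\le k/100$ at its end, with probability
$1-e^{-\Omega(k)}$. After the lock, $Z_i=v_i$ again with probability
$1-O(k^{-3})$. Finally, if the return begins with $Z_i=v_i$, then
Claim~\ref{cl:steer}(1) gives $|Z_i-v_i|\le k$ at any given time in it with
probability $1-e^{-\Omega(k)}$. The failure probabilities up to time $t$ add up
to $O(Rk^{-3})=O(k^{-2})$.
\end{proof}

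The excess has a doubly exponential upper tail. Let
$\beta_j=\theta\prod_{l<j}(2\rho_l)$. The definition of $\rho_j$ gives
\begin{equation}\label{eq:beta}
\beta_{j+1}\le\beta_j/2,\qquad \beta_j\le4\theta\rho_j,\qquad
\beta_j\le n^{-2}\ \text{ for }j\ge\lceil\log\log n\rceil+6 .
\end{equation}

\begin{claim}\label{cl:tail}
For all $i$, $t$ and $j\ge0$, we have $\Pr(Z_i(t)\ge A+j)\le\beta_j$.
\end{claim}
\begin{proof}
We use induction on $\lfloor t\rfloor$ and, for fixed $\lfloor t\rfloor$, on $j$.
The case $j=0$ is in Lemma~\ref{lem:track}. Suppose $Z_i(t)\ge A+j+1$. If the
last ball of bin $i$ arrived at a time with integer part $\lfloor t\rfloor-u$,
then the excess just before its arrival was at least $A+j+u$. By induction, the
expected number of such arrivals in that unit interval is at most
$\rho_{j+u}\beta_{j+u}=\beta_{j+u+1}/2$. The sum over $u\ge0$ is at most
$\beta_{j+1}$.
\end{proof}

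\paragraph{Many cells.}
Take $N=\lceil n/w\rceil$ independent cells, and identify $n$ of their bins with
the real bins. The other bins, fewer than $w$, are dummies. Let
$q=\lceil\sqrt N\rceil$, and give cell $g$ a head start $a_g=g/q$: at
\emph{global} time $t\ge0$ its own time is $t+a_g$. Let $\eta=w^{-2}$. By
Claim~\ref{cl:steer}(2) there is $A'=O_w(1)$ such that, with probability at
least $1-\eta$, all bins of a given cell have $|Z_i|\le A'$ at global time $0$.
We condition every cell on this event. The cells remain independent. For one
cell, the conditioning changes probabilities by at most $\eta$, and increases
expectations of nonnegative variables by a factor of at most $1/(1-\eta)$.

The \emph{record} of a cell lists the shifts used so far in the current cycle,
the outcome of each finished simulation of this cycle (the value $f(X_T)$, or a
mark that it was dropped), and the load vector of the running simulation, if
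there is one. We write it in a prefix-free code. For $f(X_T)$ we use a Shannon
code. For a virtual load vector with $u$ balls we write $u$ and then use a
Shannon code for $X_u$. The length of a record is $O_w(1)$.

The \emph{configuration} consists of all records, all excesses, and the clock
value $\lfloor qt\rfloor\bmod qP$. It determines all targets and rates. Let
$\Lambda$ be the sum of $\lambda_i$ over the real bins. For a sufficiently large
absolute constant $C_0$, we call a configuration \emph{good} if:
\begin{enumerate}
\item[(G1)] $|\Lambda-n|\le3\eta n$;
\item[(G2)] for every $j\ge0$, at most $16\theta\rho_jn$ bins have
$Z_i\ge A+j$;
\item[(G3)] $\sum_i|Z_i|\le2An$;
\item[(G4)] at most $C_0k^{-2}n$ bins are off track or have $Z_i\le-A$;
\item[(G5)] the records have total length at most $(c^*+C_0k^{-1/4})n$.
\end{enumerate}

\begin{lemma}\label{lem:good}
At any given time $t\ge0$, the configuration is good with probability
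$1-\exp(-\Omega_w(n^{2/3}))$.
\end{lemma}
\begin{proof}
Each condition concerns sums over independent cells. We first estimate their
expectations. Let $F(u)$ be the expectation, at time $u$, of a function of one
unconditioned cell's state and of $\lfloor u\rfloor$ that is bounded by
$O_w(1)$. Between integer times the cell jumps at rate at most $3w$, so $F$ is
$O_w(1)$-Lipschitz there. Since $q\to\infty$ and $a_N\to\infty$,
\begin{equation}\label{eq:avg}
\frac1N\sum_{g=1}^NF(t+a_g)=\frac1{a_N}\int_t^{t+a_N}F(u)\,du+o(1),
\end{equation}
uniformly in $t$. If $F$ has period $P$, this is its average over a cycle, up to
$o(1)$.

For (G1), Claim~\ref{cl:steer}(2) gives
\[
\int_t^{t+a_N}\E\lambda_i(u)\,du=\E L_i(t+a_N)-\E L_i(t)=a_N+O(A).
\]
So, after the conditioning, $|\E\Lambda-n|\le(2\eta+o(1))n$. The count in (G2)
has expectation at most $8\theta\rho_jn$, by Claim~\ref{cl:tail} and
\eqref{eq:beta}. The sum in (G3) has expectation at most $1.5An$, by
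Claim~\ref{cl:steer}(2). The count in (G4) has expectation $O(k^{-2}n)$ by
Lemma~\ref{lem:track}, because the times not covered by the second statement of
that lemma form a fraction $O((\tau+k)/B)=O(k^{-5})$ of a cycle.

For (G5), Lemma~\ref{lem:template}(d) shows that the shifts and outcomes take
$R\cdot O(k^{-3/4}w+\log w)=O(k^{-1/4}w)$ bits in expectation. The arrival times
of virtual balls are independent of their positions, and a simulation spends
expected time at most $1/w$ with exactly $u$ balls. So the expected length of
the rest of the record, averaged over a cycle, is at most
\[
\frac R{Pw}\sum_{u<T}\bigl(H(X_u)+O(\log w)\bigr)\le(c^*+O(k^{-1/4}))w .
\]
Here we used Lemma~\ref{lem:template}(b) and $RT/w\le P$.

Now apply Hoeffding's inequality to (G1), (G4) and (G5), and Bernstein's
inequality with Claim~\ref{cl:steer}(2) to (G3). Each fails with probability
$\exp(-\Omega_w(n))$. For a given $j$, Chernoff's bound shows that (G2) fails
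with probability $\exp(-\Omega_w(\rho_jn))$, and $\rho_jn\ge n^{2/3}/2$. It is
enough to check $j\le\lceil\log\log n\rceil$, since $\rho_j$ is constant from
there on.
\end{proof}

\begin{claim}\label{cl:count}
There are at most $2^{(c^*+O(k^{-1/6}\log k))n}$ good configurations.
\end{claim}
\begin{proof}
Write down the clock and the records, using (G5). By (G3) and (G4), the set of
bins that are off track and their excesses take
$O(k^{-2}\log(k^2A))n=O(k^{-1}\log k)n$ bits. For a bin that is on track during
a simulation, the excess is now determined. The remaining bins belong to the
$(\phi+o(1))N$ cells that are in a return, and each has at most $2k+1$ possible
excesses.
\end{proof}

The next lemma allows us to use the two choices. A cell in a return needs much
less control over its bins than two choices provide, and the surplus pays for
the extreme rates in the locks and in the overriding rule.

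\begin{lemma}\label{lem:feas}
In a good configuration, the distribution $(\lambda_i/\Lambda)$ on the real bins
is feasible.
\end{lemma}
\begin{proof}
We first show that for $0\le u\le1$,
\begin{equation}\label{eq:convex}
\sum_i(u-\lambda_i)_+\le\Bigl(1-\frac\phi2\Bigr)\frac{u^2n}4,\qquad
\sum_i(\lambda_i-2+u)_+\le\Bigl(1-\frac\phi2\Bigr)\frac{u^2n}4 .
\end{equation}
Disregard the overriding rule for the moment. In a cell with a running
simulation, any $\alpha w$ bins have total rate between $\alpha^2w$ and
$(2\alpha-\alpha^2)w$. So this cell contributes at most
$\max_\alpha(u\alpha-\alpha^2)w=u^2w/4$ to either sum. A bin with rate $0.9$ or
$1.1$ contributes at most $(u-0.9)_+\le u^2/10$, and a fraction $\phi+o(1)$ of
the cells are in a return. A bin with rate $k^{-4}$ in a lock contributes at
most $k^4u^2$, and a fraction $O(k/B)=O(k^{-9})$ of the cells are in a lock.

Now add the bins to which the overriding rule applies. Those with $Z_i\le-A$
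contribute $O(k^{-2})u^2n$, by (G4). Those with $Z_i\ge A$ contribute only to
the first sum, and only if their rate is below $u$. If $j$ is the least index
with $\rho_j<u$, then (G2) bounds their contribution by
$16\theta\rho_jnu\le16\theta u^2n$. Altogether, each sum is at most
$(1/4-0.15\phi+O(k^{-2})+o(1))u^2n$. This proves \eqref{eq:convex}.

Let $S$ be a set of $\alpha n$ real bins, where $\alpha\le1/2$, and let
$\lambda(S)$ be its total rate. Taking $u=2\alpha$ in \eqref{eq:convex}, we get
\[
(1+\phi/2)\alpha^2n\le\lambda(S)\le(2\alpha-\alpha^2-\phi\alpha^2/2)n .
\]
By (G1), $\lambda(S)\ge\alpha^2\Lambda$. This is the feasibility condition for
$S$. The condition for the complement of $S$ is
$\lambda(S)\le(2\alpha-\alpha^2)\Lambda$, and by (G1) it suffices to have
$\lambda(S)\le(2\alpha-\alpha^2-6\eta\alpha)n$. If $\alpha\ge1/(2w)$, this follows
from the displayed bound, because $\phi/(4w)\ge6\eta$. If $\alpha<1/(2w)$, it
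follows from $\lambda_i\le2-1/w$.
\end{proof}

\paragraph{The algorithm.}
Call the multiples of $1/q$ \emph{ticks}. At a tick, the clock advances and
every cell whose own time is an integer makes its scheduled update. Between
ticks the configuration is a time-homogeneous Markov chain with total jump rate
at most $3n$. For each bin, exactly one of the possible jumps gives it a ball.

The algorithm stores a good configuration and a counter. It samples the initial
configuration with its own random bits. At each tick it sets the counter to a
Poisson variable with mean $3n/q$, and it makes that many \emph{moves} before
passing to the next tick. A move performs each possible jump with probability
equal to its rate divided by $3n$, and otherwise does nothing. This reproduces
the chain exactly.

In a move, the algorithm first decides whether a real bin gets a ball, which has
probability $\Lambda/(3n)$. If not, it completes the move with its own random
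bits. If so, it waits for the next ball, places it with distribution
$(\lambda_i/\Lambda)$, and performs the jump of the selected bin. This is
possible by Claim~\ref{cl:feasible} and Lemma~\ref{lem:feas}. If the
configuration is ever not good, or the counter exceeds $n$, the algorithm gives
up and takes the first choice from then on. By Claim~\ref{cl:count}, it uses at
most $(c^*+\eps)n$ bits if $k$ is large enough in terms of $\eps$.

Every configuration that the chain visits is present just before a tick or a
move. Ticks occur at fixed times, and moves at the times of a Poisson process of
rate $3n$. So Lemma~\ref{lem:good} bounds the probability of giving up before
global time $2^{\sqrt n}$ by
\[
O(n2^{\sqrt n})\exp(-\Omega_w(n^{2/3}))=o(1/n).
\]
Assume that the algorithm does not give up by then. The number of real balls
placed in bin $i$ by global time $t$ differs from $t+Z_i$ by at most $A'+1$,
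where $Z_i$ is the current excess. By (G3), the average real load differs from
$t$ by at most $C_1=2A+A'+1$. Therefore ball $m$ is placed at a time in the
interval $W=[m/n-C_1,\,m/n+C_1]\cap[0,\infty)$, and at that time
\[
\Gap(m)\le\max_iZ_i+2C_1 .
\]
Let $j=\lceil\log\log n\rceil+6$. If an excess is greater than $A+j$ at some time
in $W$, then either this is so at the start of $W$, or the bin gets a ball
during $W$ while its excess is at least $A+j$. By Claim~\ref{cl:tail} and
\eqref{eq:beta}, the probability that this happens for some bin is
$O_w(n(\beta_{j+1}+\rho_j\beta_j))=O_w(n^{-4/3})$. Thus
$\Gap(m)\le\log\log n+A+2C_1+7$ with probability at least $1-1/n$. This proves
Theorem~\ref{thm:upper}.\qed

\section{Proof of Theorem \ref{thm:const}}\label{sec:const}
In this section entropy is measured with natural logarithms. The quantities in
\eqref{eq:def} are still in bits.

For the upper bound we analyze the greedy strategy with ties broken in a fixed
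order. Let $\omega$ be uniform in $[0,1)^n$, let $Y_t=X_t+\omega$, and always
choose the bin with the smaller coordinate of $Y_t$. Put
$\Gamma(y)=n^{-2}\sum_{i,j}|y_i-y_j|$, and let $\bar y$ be the mean of the
coordinates of $y$. Given $Y_t=y$, the chosen coordinate has expectation
$\bar y-\Gamma(y)/2$. So one step changes $\sum_i(y_i-\bar y)^2$ by
$1-1/n-\Gamma(y)$ in expectation. This sum is nonnegative and is initially at
most $n$. Hence
\[
\sum_{t=1}^T\E\,\Gamma(Y_t)\le T+n+1 .
\]
The differential entropy of $Y_t$ equals $H(X_t\mid\omega)$, and $Y_t$ lies in
the slab $V=\{y:t/n\le\bar y\le t/n+1\}$. By Gibbs' inequality,
\[
H(X_t\mid\omega)\le n\,\E\,\Gamma(Y_t)+\ln\int_Ve^{-n\Gamma(y)}\,dy .
\]
Sort the coordinates of $y$, and let $d_1,\dots,d_{n-1}$ be the consecutive
differences. Then $n\Gamma(y)=\sum_j2j(n-j)d_j/n$. Given the differences, the
smallest coordinate ranges over an interval of length $1$. So the integral
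equals
\[
n!\prod_{j=1}^{n-1}\frac n{2j(n-j)}=\frac{n^{n+1}}{2^{n-1}n!}\le2n(e/2)^n .
\]
Each fixed $\omega$ defines a strategy. Therefore
\[
h_n(T)\ln2\le\ln(e^2/2)+\frac{n+1}T+\frac{\ln(2n)}n .
\]
Let $T\to\infty$ along multiples of $bn$, use Claim~\ref{cl:super}, and then let
$n\to\infty$. We get $h(b)\le\log(e^2/2)=1.885\ldots$ for every $b$.

For the lower bound we need a logarithmic Sobolev inequality on $\Z$. Let
\[
\psi(z)=\frac12\ln\frac{\pi e}{2z}-\frac z2\qquad(z>0).
\]
This function is convex and decreasing.

\begin{claim}\label{cl:lsi}
Every finitely supported distribution $\mu$ on $\Z$ satisfies
$H(\mu)\ge\psi(\mathcal E)$, where
$\mathcal E=\sum_x(\sqrt{\mu_{x+1}}-\sqrt{\mu_x})^2$.
\end{claim}
\begin{proof}
We use Stam's inequality~\cite{Stam}: if $F\colon\mathbb R\to[0,\infty)$ is
Lipschitz and compactly supported and $\int F^2=1$, then
\[
-\int F^2\ln F^2\ge\frac12\ln\frac{\pi e}{2\int(F')^2}.
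\]
For each $x$ with $\mu_x+\mu_{x+1}>0$, write $\sqrt{\mu_x}=r(1-d)$ and
$\sqrt{\mu_{x+1}}=r(1+d)$. Join these two values by a linear piece over an
interval of length $\ell=(1+d^2)/(1+d^2/3)\ge1$. Let $F$ be the concatenation of
the pieces, extended by zero. On one piece,
$\int F^2=(\mu_x+\mu_{x+1})/2$ and $\int(F')^2\le4r^2d^2$. In total,
$\int F^2=1$ and $\int(F')^2\le\mathcal E$.

Let $g(d)=(1+d)^2\ln(1+d)+(1-d)^2\ln(1-d)$. This function is even, it is
nonnegative by convexity of $z\ln z$, and $g''(d)=6+2\ln(1-d^2)\le6$. Hence
$g(d)-g(ud)\le3d^2(1-u^2)$ for $0\le u\le1$. On one piece,
\[
\frac{\mu_x\ln\mu_x+\mu_{x+1}\ln\mu_{x+1}}2-\int F^2\ln F^2
=r^2\Bigl(g(d)-\ell\int_0^1g(ud)\,du\Bigr)\le2r^2d^2 .
\]
Summing over the pieces gives $H(\mu)\ge-\int F^2\ln F^2-\mathcal E/2$, and the
claim follows.
\end{proof}

Take any strategy, and let $T=bn$. Let $\mu_t$ be the distribution of $X_t$, and
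let $\mu=\frac1T\sum_{t=1}^T\mu_t$. The $\mu_t$ have disjoint supports, so
$H(\mu)=\ln T+\frac1T\sum_tH(X_t)$. The entropy of a vector is at least the sum
of the conditional entropies of each coordinate given all the others. Apply
Claim~\ref{cl:lsi} to these conditional distributions and use the convexity of
$\psi$. We obtain
\begin{equation}\label{eq:tensor}
\frac{H(\mu)}n\ge\psi\Bigl(2-\frac2{nT}\sum_{t=1}^{T-1}K_t\Bigr),\qquad
K_t=\sum_{x,i}\sqrt{\mu_t(x)\mu_{t+1}(x+e_i)},
\end{equation}
where $e_i$ is the $i$th unit vector. Jensen's inequality, applied with the
joint distribution of $X_t$ and $X_{t+1}$, gives
\[
\ln K_t\ge H(X_{t+1}\mid X_t)-\tfrac12\bigl(H(X_{t+1})-H(X_t)\bigr).
\]
Given $X_t$, the distribution of the next ball is feasible, so it is majorized
by $((2i-1)/n^2)_{i\le n}$. By convexity of $z\ln z$, its entropy is at least
\[
\ln n-\int_0^12u\ln(2u)\,du=\ln(n\sqrt e/2).
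\]
Also $H(X_T)\le n\ln(e(1+b))$, since the average load is $b$. The inequality of
arithmetic and geometric means now yields
\[
\frac1{T-1}\sum_{t=1}^{T-1}K_t\ge
\frac{n\sqrt e}2\exp\Bigl(-\frac{n\ln(e(1+b))}{2(T-1)}\Bigr).
\]
Substitute this in \eqref{eq:tensor}, let $n\to\infty$, and then let
$b\to\infty$. We conclude that
\[
c^*\ge\frac{\psi(2-\sqrt e)}{\ln2}=1.548\ldots,
\]
which completes the proof of Theorem~\ref{thm:const}.\qed

\end{document}
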